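# Deterministic spectral sparsification in nearly logarithmic space and in NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute spectral sparsifiers with $O(n\log n/\varepsilon^2)$ edges deterministically in space $O(\log n\log\log n)$. For fixed $\varepsilon$, we compute sparsifiers of the optimal size $O(n/\varepsilon^2)$ in space $\log n\,(\log\log n)^{O(1)}$. Both bounds are for polynomially bounded weights. This answers one question of Doron, Murtagh, Vadhan and Zuckerman, and a second for fixed $\varepsilon$. We also construct sparsifiers of size $O(n/\varepsilon^2)$ in deterministic NC for every $\varepsilon$.

## 1. Introduction

An *$\varepsilon$-sparsifier* of a weighted graph $G$ is a reweighted subgraph $H$ whose Laplacian satisfies $(1-\varepsilon)L_G\preceq L_H\preceq(1+\varepsilon)L_G$ [ST]. Throughout, $G$ is simple, has $n$ vertices and has integer weights in $[1,W]$. We put $N=nW$ and assume $0<\varepsilon<1/2$.

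### Previous results

Spielman and Srivastava [SS] obtained $O(n\log n/\varepsilon^2)$ edges by random sampling. Batson, Spielman and Srivastava [BSS] obtained the optimal $O(n/\varepsilon^2)$ with a sequential deterministic algorithm. Fast randomized algorithms reach the same size [LS].

The best deterministic small-space result we know is due to Doron, Murtagh, Vadhan and Zuckerman [DMVZ]. It gives $O(n^{1+2/k}\log n/\varepsilon^2)$ edges in space $O(k\log N+\log N\log\log N)$, so it needs space of order $\log^2 n$ to match [SS]. They asked:

1. Can $O(n\log n/\varepsilon^2)$ edges be achieved deterministically in nearly logarithmic space?
2. Can $O(n/\varepsilon^2)$ edges be achieved in nearly logarithmic space, even with randomness?

In August 2026, Marcussen, Pyne and Rubinfeld [MPR] obtained $O(n\log n/\varepsilon^2)$ edges in *catalytic* logspace, which allows an additional polynomial-size tape. They noted that the problem was not known to be in deterministic NC. The announced theorem $\mathsf L=\mathsf{BPL}$ [OAI] concerns decision problems. We know no way to obtain a sparsifier from it, and we do not use it.

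### New results

**Theorem 1.** An $\varepsilon$-sparsifier with $O(n\log n/\varepsilon^2)$ edges can be computed deterministically in space $O(\log N\log\log N)$, uniformly in $\varepsilon$.

**Theorem 2.** An $\varepsilon$-sparsifier with $O(n/\varepsilon^2)$ edges can be computed deterministically in space
$$\varepsilon^{-2}\log N\cdot\big(\log(\varepsilon^{-1}\log N)\big)^{O(1)}.$$

**Theorem 3.** Given $b_1,\dots,b_m\in\mathbb Q^n$, positive rational weights $w_e$, and $\varepsilon$, one can compute in deterministic NC weights $w'_e\ge0$, only $O(n/\varepsilon^2)$ of them nonzero, such that
$$(1-\varepsilon)\sum_e w_eb_eb_e^T\preceq\sum_e w'_eb_eb_e^T\preceq(1+\varepsilon)\sum_e w_eb_eb_e^T .$$
In particular, graph sparsifiers of optimal size can be computed in NC.

Theorem 1 settles question 1. Theorem 2 settles question 2, without randomness, for fixed $\varepsilon$ and more generally for $\varepsilon\ge(\log\log N)^{-O(1)}$. We do not settle question 2 for much smaller $\varepsilon$, and we do not reach space exactly $O(\log N)$.

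Vaughn's recent partial-colouring algorithm [Va] also works with trace powers, and trades its tolerance against the number of matrix products. We therefore claim no priority for parallel depth $\mathrm{poly}(\log n,1/\varepsilon)$. The point of Theorem 3 is that the depth stays polylogarithmic for every $\varepsilon$.

### Ideas and credit

We start from the observation of Alon and Nussboim [AN] that the expected trace of a $k$-th power is the same under $k$-wise and full independence. [DMVZ] apply this directly to sparsification, at a cost of $k\log n$ random bits.

We show that these traces have small Fourier $\ell_1$-norm on every graph, as a consequence of the localization of electrical flows [SRS]. Small-bias bits therefore fool them at a much lower cost. Small bias was used with the trace method on bounded-degree graphs in [MOP].

We also borrow the following ideas:

- gradually increasing independence [CRSW, GKM], and sampler composition [XZ] (see also [CW]);
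- sparsification by partial colouring [RR, LWZ], and the moving barrier of [BSS];
- freezing dangerous variables [Be];
- walks with pairwise independent steps [GGR].

## 2. Tools

Logarithms are base 2, and $C$ denotes absolute constants that may change from line to line. We assume $n$ is large, adding isolated vertices or zero coordinates if necessary. Matrix norms are operator norms unless marked otherwise.

### Notation

Let $V$ be the matrix with rows $\sqrt{w_e}\,b_e^T$ for $e\in[m]$. For a graph, $b_e$ is the signed incidence vector of the edge $e$. Put
$$L=V^TV,\qquad \Pi=VL^+V^T .$$
Then $\Pi$ is an orthogonal projection of rank at most $n$. Let $v_e$ be its $e$-th column. For $x\in\mathbb R^m$, let $D_x=\operatorname{diag}(x)$ and
$$X(x)=\Pi D_x\Pi=\sum_e x_ev_ev_e^T .$$
We regard $X(x)$ as an operator on the range of $\Pi$. Thus $X(\mathbf 1)=I$, $\langle v_e,v_f\rangle=\Pi_{ef}$ and $\|X(x)\|\le\|x\|_\infty$. Nonnegative weights $w_ey_e$ form an $\varepsilon$-sparsifier exactly when $\|X(y)-I\|\le\varepsilon$.

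### Cited facts

**(F1) Moments.** Let $S=\sum_iZ_i$, where the $Z_i$ are independent, mean-zero, symmetric $r\times r$ matrices with $\|Z_i\|\le b$ and $\|\sum_i\mathbb EZ_i^2\|\le\sigma^2$. For even $k$, integrating the matrix Bernstein inequality [Tr] gives
$$\mathbb E\operatorname{tr}S^k\le r^2\big(C(\sigma\sqrt k+bk)\big)^k. \tag{1}$$
If $Z_i=\xi_iA_i$ with fixed $A_i$ and uniform signs $\xi_i$, the matrix Khintchine inequality [Bu] gives
$$\mathbb E\operatorname{tr}S^k\le r(k\sigma^2)^{k/2}. \tag{2}$$

**(F2) Generators.** A $k$-wise independent function between strings of at most $a$ bits needs $O(ka)$ random bits. A distribution on $\{\pm1\}^q$ is *$\delta$-biased* if every nonempty product of distinct coordinates has mean at most $\delta$ in absolute value. Such a distribution needs $O(\log(q/\delta))$ random bits [NN, AGHP]. Both generators run in space linear in the seed length.

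**(F3) Localization** [SRS]. For every weighted graph on $n$ vertices, the entrywise absolute value $|\Pi|$ satisfies $\||\Pi|\|\le K$, where $K=C\log^2n$.

**(F4) Computing $\Pi$.** For a graph, $\Pi$ can be computed to error $\gamma$ in space $O(\log N\log\log(N/\gamma)+\log(1/\gamma))$. This follows by applying the pseudoinverse algorithm of [MRSV] to each component, viewing weights as multiplicities. For arbitrary rational vectors, $\Pi$ can be computed to polynomially many bits in NC [Cs, Mu].

### Computation

A composition of $T$ computations, each using space $S$, needs space $O(TS)$, since intermediate bits can be recomputed on demand. Matrix multiplication is in logspace.

For a symmetric $m\times m$ matrix $A$ and even $q$,
$$\|A\|\le(\operatorname{tr}A^q)^{1/q}\le m^{1/q}\|A\|.$$
So $O(\log(\gamma^{-1}\log m))$ squarings determine $\|A\|$ within a factor $1+\gamma$. Every test below leaves a gap between the values it must accept and those it must reject. An approximation of $\Pi$ therefore suffices in the algorithms. The analysis uses the exact $\Pi$.

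### The trace lemma

The *mass* of a function on $\{\pm1\}^q$ is the sum of the absolute values of its Fourier coefficients. Mass is subadditive and submultiplicative. Replacing uniform bits by $\delta$-biased bits changes an expectation by at most $\delta$ times the mass.

**Lemma 4.** Let $\Pi$ come from a graph. Let $\Pi_1,\dots,\Pi_t$ be fixed matrices with $|\Pi_i|\le|\Pi|$ entrywise. Let $D_1,\dots,D_t$ be diagonal matrices whose entries are functions of mass at most $R$. Then $\operatorname{tr}(\Pi_1D_1\cdots\Pi_tD_t)$ has mass at most $m(RK)^t$.

*Proof.* Expand the trace over closed sequences of indices. The mass is at most $R^t\operatorname{tr}|\Pi|^t$, which is at most $m(RK)^t$ by (F3). ∎

## 3. A matrix sampler

The following sampler matches the error of independent sampling up to a constant factor. We need it to handle small $\varepsilon$.

**Lemma 5.** Let $\nu$ be large, let $s$ be a power of two with $(\log\nu)^{64}\le s\le\nu$, and let $\ell\le\log^2\nu$. There is a generator, with seed length and workspace $O(\ell+\log\nu\log\log\nu)$, that outputs individually uniform strings $\omega_1,\dots,\omega_s\in\{0,1\}^\ell$ and has the following property.

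Suppose $Z_1,\dots,Z_s$ map $\{0,1\}^\ell$ to symmetric matrices of dimension at most $\nu$, and
$$\mathbb EZ_i=0,\qquad\|\mathbb EZ_i^2\|\le1,\qquad\|Z_i(\omega)\|\le\log\nu .$$
Then $\|\sum_iZ_i(\omega_i)\|\le C\sqrt{s\log\nu}$ with probability at least $0.9$.

Moreover, if $\ell=1$ and the $Z_i$ are given, one can find in NC values $\omega_i$ with $\|\sum_iZ_i(\omega_i)\|\le\sqrt s\,(\log\nu)^{O(1)}$.

*Proof.* **Construction.** Let $a_0=2^i\log s$, where $i\ge0$ is least such that $a_0\ge\ell$. Put $a_j=\lceil a_{j-1}/2\rceil$ and $S_j=2^{a_j}$. Let $J$ be the last index with $S_J\ge(\log\nu)^{64}$. Then $J=O(\log\log\nu)$, $S_J\le(\log\nu)^{128}$, and $s$ occurs among $S_0,\dots,S_J$. Define
$$s_j=\min(s,S_j),\qquad g_j=s_{j-1}/s_j,\qquad\Omega_j=[S_j^8].$$
Either $g_j=1$, or $S_j/2\le g_j\le S_j=s_j$. Identify $[s_{j-1}]$ with $[s_j]\times[g_j]$.

Let $k_j$ be the least even integer that is at least $448\log\nu/a_j$. Make the following independent choices.

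- For $1\le j\le J$, choose a $2k_j$-wise independent function $h_j:\Omega_j\times[g_j]\to\Omega_{j-1}$.
- Choose $2\lceil\log\nu\rceil$-wise independent points $z_1,\dots,z_{s_J}\in\Omega_J$.

At level $J$, position $i$ holds $z_i$. If position $i$ at level $j$ holds $z$, then position $(i,t)$ at level $j-1$ holds $h_j(z,t)$. Let $\omega_i$ be the first $\ell$ bits held by position $i$ at level 0. Each $\omega_i$ is uniform.

The function $h_j$ costs $O(\log\nu+a_j)$ bits, and the points $z_i$ cost $O(\log\nu\log\log\nu)$ bits. The total is as claimed.

**Analysis.** Let $Z_i^0=Z_i$, viewed as a function on $\Omega_0$. For $i\in[s_j]$ and $z\in\Omega_j$, define
$$F_i^j(z)=g_j^{-1/2}\sum_{t\in[g_j]}Z^{j-1}_{(i,t)}(h_j(z,t)),\qquad\mu_i^j=\mathbb E_zF_i^j(z),\qquad Z_i^j=F_i^j-\mu_i^j .$$
Telescoping gives
$$s^{-1/2}\sum_iZ_i(\omega_i)=s_J^{-1/2}\sum_iZ_i^J(z_i)+\sum_{j=1}^Js_j^{-1/2}\sum_i\mu_i^j. \tag{3}$$

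Fix $j$ and write $S=S_j$, $g=g_j$, $k=k_j$. Call stage $j$ *good* if, for every $i$:

- (a) $\|\mu_i^j\|\le S^{-2}$;
- (b) $\|\mathbb E_zF_i^j(z)^2-g^{-1}\sum_t\mathbb E(Z^{j-1}_{(i,t)})^2\|\le S^{-2}$;
- (c) if $g>1$, then $\|F_i^j(z)\|\le S^{1/8}/2$ for every $z$.

If stages $1,\dots,j$ are good, then
$$\|\mathbb E(Z_i^j)^2\|\le2,\qquad\|Z_i^j(z)\|\le S_j^{1/8}. \tag{4}$$
Indeed, by (b), each stage increases the variance bound by at most $S^{-2}$. During the initial stages with $g=1$, the norms stay below $\log\nu+1$ by (a). Afterwards (a) and (c) apply.

Assume the stages before $j$ are good, so that $\|Z_i^{j-1}(z)\|\le S^{1/4}$. If $h_j$ were fully random, each matrix in (a)–(c) would be a sum of independent mean-zero matrices, with these parameters in (F1):

| Matrix | Summed over | $\sigma+b$ at most |
|---|---|---|
| (a) | $(z,t)$ | $CS^{-4}$ |
| (b) | $z$ | $CS^{-5/2}$ |
| (c) | $t$ | $C$ |

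For (b) we used $\|F_i^j(z)\|^2\le gS^{1/2}\le S^{3/2}$.

The trace of the $k$-th power of each matrix is a sum of terms involving at most $2k$ values of $h_j$. So (1) remains valid for the actual $h_j$. We have $\nu^{14/k}\le S^{1/32}$ and $k\le S^{1/32}$. By Markov's inequality, each matrix has norm at most $CS^{1/16}(\sigma+b)$, except with probability $\nu^{-12}$.

This gives (a)–(c) with a factor 2 to spare. There are at most $3\nu^9$ conditions, because $S\le\nu$ when $g>1$. Thus stage $j$ fails with probability at most $3\nu^{-3}$.

If all stages are good, the double sum in (3) has norm at most $\sum_jS_j^{-3/2}\le1$. By (4), the first term on the right of (3) has $\sigma^2\le2$ and $b\le1/\log\nu$. Using (1) with $k=2\lceil\log\nu\rceil$, its norm is at most $C\sqrt{\log\nu}$ with probability $0.99$. This proves the first claim.

If $\ell=1$, each $h_j$ has only $\mathrm{poly}(\nu)$ seeds and each $\Omega_j$ has polynomial size. For $j=1,\dots,J$ in turn, test all seeds in parallel and select a good one. Then choose the $z_i$ arbitrarily. By (4), the right side of (3) has norm at most $S_J^{5/8}+1$. ∎

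## 4. Proof of Theorem 1

**Proposition 6.** Let $P$ be a power of two with $C_1\log n\le P<n$, where $C_1$ is a large constant. With $O(\log n\log P)$ random bits one can generate $y\in\{0,\dots,n\}^m$ such that:

1. $\|X(y)-I\|\le C\sqrt{\log n/P}$, except with probability $n^{-10}$;
2. $\mathbb E|\operatorname{supp}y|=O(nP)$;
3. $\|\mathbb EX(y)-I\|\le n^{-10}$ and $\|\mathbb E(X(y)-I)^2\|\le2/P$.

Given the diagonal of $\Pi$ to error $1/(2n)$, the workspace is linear in the seed length.

*Proof.* Compute powers of two $q_e$ with $\Pi_{ee}+1/n\le q_e\le4(\Pi_{ee}+1/n)$. Then $\sum_eq_e\le8n$.

Put $d_J=P$ and $d_{j-1}=d_j^8$, where $J$ is least such that $d_0\ge n$. Thus $J=O(\log\log n)$. Define
$$\pi_e^j=\min(1,d_jq_e),\qquad\rho_e^j=\pi_e^j/\pi_e^{j-1}.$$
Then $\pi_e^0=1$, and $\rho_e^j$ is a power of two in $[d_j^{-7},1]$.

For $j<J$, let $k_j$ be the least even integer that is at least $112\log n/\log d_j$. Let $k_J=2\lceil\log n\rceil$. All $k_j$ are at most $P$.

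Round $j\in[J]$ uses a fresh string of bias
$$\delta_j=n^{-30}(Kd_j^8)^{-k_j},$$
in which edge $e$ owns $\log(1/\rho_e^j)$ bits. Put $\zeta_e^j=1/\rho_e^j$ if all these bits are $+1$, and $\zeta_e^j=0$ otherwise. Both $\zeta_e^j$ and $\zeta_e^j-1$ have mass at most $d_j^7$. Let $y_e^j=\prod_{i\le j}\zeta_e^i$ and $y=y^J$, so that $y_e\in\{0,1/\pi_e^J\}$.

Since $K\le d_j^{O(1)}$, each round $j<J$ costs $O(\log n)$ bits. The last round costs $O(\log n\log P)$ bits. This gives the stated seed length.

*Property 1.* Condition on the first $j-1$ rounds, and suppose $I/2\preceq X(y^{j-1})\preceq2I$. Let $H$ be the graph with weights $w_ey_e^{j-1}$, with its own projection $\Pi^H$ and map $X_H$. Write $d=d_j$ and $k=k_j$.

Every edge of $H$ with $\rho_e^j<1$ has $\pi_e^j=dq_e$. Hence
$$\Pi^H_{ee}/\rho_e^j\le2q_e/\pi_e^j=2/d .$$
With uniform bits, $X_H(\zeta^j-\mathbf 1)$ therefore satisfies (F1) with $b,\sigma^2\le2/d$.

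By Lemma 4 applied to $H$, using biased bits changes the $k$-th trace moment by at most $\delta_jm(Kd^7)^k\le d^{-k}$. That moment is thus at most $2n^2(C\sqrt{k/d})^k$. Except with probability $2n^{-12}$,
$$\|X_H(\zeta^j-\mathbf 1)\|\le\epsilon_j:=Cn^{14/k}\sqrt{k/d}.$$

For $j<J$ we have $n^{14/k}\le d^{1/8}$ and $k\le P\le d^{1/8}$, so $\epsilon_j\le Cd_j^{-1/4}$. Also $\epsilon_J\le C\sqrt{\log n/P}$. Hence
$$\sum_j\epsilon_j\le C\sqrt{\log n/P}\le1/4 .$$
Multiplying the factors $1\pm\epsilon_j$ maintains the inductive assumption and proves property 1.

*Properties 2 and 3.* With uniform bits, the $y_e$ are independent with mean 1, and
$$\mathbb E(X(y)-I)^2=\sum_e(1/\pi_e^J-1)\Pi_{ee}\,v_ev_e^T\preceq I/P .$$

Each of $\mathbb Ey_e$ and $\mathbb Ey_ey_f$ is a product of $J$ factors, one per round. With uniform bits these factors are at least 1, and their product is at most $n$. Bias changes each factor by at most $\delta_jd_j^{14}\le n^{-30}$, so it changes the product by at most $n^{-28}$.

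Summing over $e$ and $f$ proves property 3. Property 2 follows from $\Pr[y_e\ne0]=\pi_e^J\,\mathbb Ey_e\le2Pq_e$. ∎

**Proof of Theorem 1.** If $\varepsilon^2\le(\log n)/n$, output $G$. Otherwise let $P_0=\Theta(\log n)$ be the least value allowed in Proposition 6. Let $s=\Theta(\varepsilon^{-2})$ be a power of two, with a large implied constant. Then $s\le n$.

If $s<(\log n)^{64}$, generate $y$ by Proposition 6 with $P=sP_0$.

Otherwise use $P=P_0$, and write $y(\omega)$ for the output on seed $\omega$. This seed has length $\ell=O(\log n\log\log n)$. Let $\Delta(\omega)=X(y(\omega))-I$ when the bound in property 1 holds, and $\Delta(\omega)=0$ otherwise.

Since $\|X(y(\omega))-I\|\le n$ always, we have $\|\mathbb E\Delta\|\le2n^{-9}$. Also $\mathbb E\Delta^2\preceq(2/P)I$. So Lemma 5 applies with $\nu=n$ and
$$Z_i=\sqrt{P/2}\,(\Delta-\mathbb E\Delta).$$
Put $y=s^{-1}\sum_iy(\omega_i)$. Each $\omega_i$ is uniform, so with probability at least $0.9-sn^{-10}$,
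$$\|X(y)-I\|\le C\sqrt{\log n/(sP)}+2n^{-9}.$$

In both cases we have used $O(\log n\log\log n)$ random bits. Applying Markov's inequality to the support, we see that some seed gives
$$\|X(y)-I\|\le\varepsilon/2,\qquad|\operatorname{supp}y|\le CnsP_0 .$$
Enumerate the seeds. For each, count the support and distinguish error at most $\varepsilon/2$ from error above $\varepsilon$. This takes $\Pi$ to inverse-polynomial accuracy and $O(\log\log n)$ squarings. Output the first graph that passes. By (F4), the total space is $O(\log N\log\log N)$. ∎

## 5. A partial-colouring walk

In this section $\Pi$ may come from arbitrary vectors. Let $\theta$ be a power of two with $\sqrt{n/m}\le\theta\le1/4$. A *$\theta$-colouring* is a vector $x\in[-1,1]^m$ that has at least $m/4$ coordinates equal to $\pm1$ and satisfies $\|X(x)\|\le640\theta$.

### From colourings to sparsifiers

Given a $\theta$-colouring, negate it if necessary so that at least $m/8$ coordinates equal $-1$. Replace $w_e$ by $w_e(1+x_e)$ and discard the zero weights. This removes at least an eighth of the edges, with relative spectral error at most $640\theta$.

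Start with $m_0$ edges, and repeat while $m>C_2^2n/\varepsilon^2$, recomputing $\Pi$ each time. There are at most
$$R=\max\{1,\lceil\log_{8/7}(m_0\varepsilon^2/n)\rceil\}$$
rounds. In each round take $\theta$ to be the least power of two with
$$\theta\ge\max\{\sqrt{n/m},\ \varepsilon/(C_2R)\}. \tag{5}$$
The values $\sqrt{n/m}$ grow geometrically and stay below $\varepsilon/C_2$, so $\sum\theta\le34\varepsilon/C_2$. For large $C_2$, the result is an $(\varepsilon/3)$-sparsifier with $O(n/\varepsilon^2)$ edges.

### The walk

Fix an integer $p\ge1$, a number $B\ge1$ and a power of two $\eta\le(pB)^{-3}$. Define
$$u_t=40\theta(1+\eta^2/16)^t,$$
$$\Phi_t(x)=n+\sum_{j=1}^p\operatorname{tr}\big(X(x)/u_t\big)^{2j},\qquad\Gamma_t(x)=\frac{\Phi_t(x)}n-\frac{|x|^2}m .$$
Note that $\Gamma_t\ge0$ on $[-1,1]^m$. The walk starts at $x=0$ and maintains, at time $t$,
$$x\in[-1,1]^m\cap\eta\mathbb Z^m,\qquad\Gamma_t(x)\le1-t\eta^2/8. \tag{6}$$
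This invariant implies $t\le8/\eta^2$, $u_t\le80\theta$ and $\Phi_t(x)\le2n$. The walk stops once at least $m/4$ coordinates equal $\pm1$.

Suppose it has not stopped, and put $M=X(x)/u_t$. Define the *load* of $e$ to be $\sum_{j=0}^pv_e^TM^{2j}v_e$. The loads sum to at most $2n$, so at most $m/4$ of them exceed $8\theta^2$.

Choose a set $A\subseteq\{e:|x_e|<1\}$ that contains every such $e$ of load at most $8\theta^2$, and none of load above $9\theta^2$. Then $|A|\ge m/2$, and $|v_e|\le3\theta$ for $e\in A$.

For a sign vector $\xi$, let $\xi_A$ agree with $\xi$ on $A$ and vanish elsewhere. Put
$$Y=X(\xi_A),\qquad x'=x+\eta\xi_A .$$
Then $x'$ again lies in $[-1,1]^m\cap\eta\mathbb Z^m$.

**Lemma 7.** Suppose that $\xi$ and $-\xi$ have the same distribution, that the coordinates of $\xi$ are pairwise uncorrelated, and that $\mathbb E\operatorname{tr}Y^{2j}\le n(B\theta)^{2j}$ for $1\le j\le p$. Then
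$$\mathbb E\,\Gamma_{t+1}(x')\le\Gamma_t(x)-3\eta^2/8 .$$

*Proof.* Write $\Phi=\Phi_t(x)$, $\Psi=\sum_{j=1}^pj\operatorname{tr}M^{2j}$ and $\alpha=\eta/u_t\le\eta/(40\theta)$. Expand $\mathbb E\operatorname{tr}(M+\alpha Y)^{2j}$ in powers of $\alpha$. The odd powers vanish by symmetry.

*Second order.* This term equals
$$\alpha^2j\sum_{a+b=2j-2}\ \sum_{e\in A}(v_e^TM^av_e)(v_e^TM^bv_e).$$
Put $c_{e,a}=v_e^T(M^2)^{a/2}v_e$. Since $j=(a+b+2)/2$, the absolute values of these terms, summed over $j$, total at most
$$\alpha^2\sum_{e\in A}\Big(\sum_{a=0}^{2p-2}(a+1)c_{e,a}\Big)\Big(\sum_{b=0}^{2p-2}c_{e,b}\Big).$$

Now use $2|\lambda|^{2i+1}\le\lambda^{2i}+\lambda^{2i+2}$. The second factor is at most twice the load, hence at most $18\theta^2$. The first factor, summed over $e$, is at most $\sum_{j=0}^p(4j+2)\operatorname{tr}M^{2j}\le2\Phi+4\Psi$. So the second-order terms total at most
$$\eta^2(0.0225\,\Phi+0.045\,\Psi).$$

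*Higher orders.* Consider a product of $i$ factors $Y$ and $2j-i$ factors $M$. By Hölder's inequality for Schatten norms and Jensen's inequality, its expected trace has absolute value at most
$$(\operatorname{tr}M^{2j})^{1-i/(2j)}(\mathbb E\operatorname{tr}Y^{2j})^{i/(2j)}\le\Phi\,(B\theta)^i .$$
There are at most $(2p)^i$ such products. So the terms with $i\ge4$, over all $j$, total at most
$$p\,\Phi\sum_{i\ge4}(pB\eta/20)^i\le10^{-3}\eta^2\Phi .$$

*Moving the barrier.* Replacing $u_t$ by $u_{t+1}$ multiplies the $j$-th trace by $(1+\eta^2/16)^{-2j}\le1-j\eta^2/16$. This lowers the zeroth-order terms by at least $\eta^2\Psi/16\ge0.045\,\eta^2\Psi$. It does not enlarge the other terms in absolute value.

Therefore $\mathbb E\Phi_{t+1}(x')\le\Phi+0.05\,\eta^2n$. Finally, $\mathbb E|x'|^2=|x|^2+\eta^2|A|\ge|x|^2+\eta^2m/2$. ∎

## 6. Proof of Theorem 2

Each step of the walk costs at least logarithmic space, so we can afford very few steps. We take $p$ of order $\log\log m$ when $\theta$ is constant. The potential then bounds only the number of large eigenvalues.

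To control their size, we use the fact that edges in $A$ have very small overlap with the corresponding eigenspaces. Those eigenvalues therefore move only to second order.

**Proposition 8.** Let $\Pi$ come from a graph, and let $p=\lceil C_3\log(\theta^{-1}\log m)\rceil$ for a large constant $C_3$. Given $\Pi$ to error $2^{-Cp^2\log m}$, a $\theta$-colouring can be computed in space $\theta^{-2}p^{O(1)}\log m$. Its entries are dyadic rationals with $O(p)$ bits.

*Proof.* Let $B=5\sqrt p$, and let $\eta$ be the largest power of two that is at most $\theta(pB)^{-3}$. Along with (6), we maintain
$$\|X(x)\|\le\lambda_t:=480\theta+20\theta\eta^2t. \tag{7}$$
Since $t\le8/\eta^2$, we have $\lambda_t\le\Lambda:=640\theta$.

Put $k=2\lceil\log m\rceil$. We choose $\xi$ from a space of bias
$$\delta=m^{-1}\big(\theta\eta/(8K)\big)^{4pk}.$$
Its seed length is $O(p^2\log m)$. Fix the current $x$ and write $X=X(x)$. We show that some seed satisfies
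$$\Gamma_{t+1}(x')\le\Gamma_t(x)-\eta^2/4,\qquad\|X(x')\|\le\lambda_t+2\theta\eta^2. \tag{8}$$

**Step 1: two moment bounds.** Let $Q=(X/\Lambda)^p$, $a_e=Qv_e$ and $\tau=8^{-p}$. Then $\|Q\|\le1$ and $\sum_ea_ea_e^T\preceq I$. For $e\in A$, the load bound gives
$$|a_e|^2\le(u_t/\Lambda)^{2p}\cdot9\theta^2\le\tau^2 .$$
With all sums taken over $A$, define
$$Z_1=QYQ=\sum_e\xi_ea_ea_e^T,$$
$$Z_2=Q\Big(Y^2-\sum_e|v_e|^2v_ev_e^T\Big)Q=\sum_{e\ne f}\xi_e\xi_f\Pi_{ef}\,a_ea_f^T .$$
We claim that, for uniform signs,
$$\mathbb E\operatorname{tr}Z_i^k\le(Ck\tau)^k\qquad(i=1,2). \tag{9}$$
For $Z_1$ this follows from (2) with $\sigma\le\tau$, since $m^{1/k}\le2$.

For $Z_2$ we decouple. Given $S\subseteq A$, put
$$c_e=QX(\xi_{A\setminus S})v_e=\sum_{f\in A\setminus S}\xi_f\Pi_{ef}a_f,\qquad T_S=\sum_{e\in S}\xi_e(a_ec_e^T+c_ea_e^T).$$
Then $Z_2=2\,\mathbb E_ST_S$ for a uniformly random subset $S$. By convexity, it suffices to bound $T_S$ for fixed $S$.

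Condition on the signs outside $S$. We have $\sum_ec_ec_e^T\preceq I$, and
$$(ac^T+ca^T)^2\preceq2|c|^2aa^T+2|a|^2cc^T$$
for all vectors $a,c$. So (2) applies to $T_S$ with $\sigma^2\le2\max_e|c_e|^2+2\tau^2$.

Also $\sum_{f\in A}\Pi_{ef}^2|a_f|^2\le\tau^2\Pi_{ee}\le\tau^2$. Applying (2) to the symmetric dilation of the vector $c_e$ gives $\mathbb E|c_e|^k\le(m+1)(k\tau^2)^{k/2}$. Bounding $\max_e|c_e|^k$ by $\sum_e|c_e|^k$ proves (9).

**Step 2: small bias.** Let $\Pi^\circ$ be $\Pi$ with its diagonal set to zero, and let $D=D_{\xi_A}$. Then
$$Q^2=\Lambda^{-2p}(\Pi D_x)^{2p}\Pi,\qquad\operatorname{tr}Z_1^k=\operatorname{tr}(Q^2D)^k,\qquad\operatorname{tr}Z_2^k=\operatorname{tr}(Q^2D\Pi^\circ D)^k .$$
By Lemma 4, both traces have mass at most $m(K/\theta)^{4pk}$. Bias changes their expectations by at most $\tau^k$, so (9) still holds. In particular, $\mathbb E\|Z_i\|\le Ck8^{-p}$.

Let $\mathcal E$ be the event that $\|Z_1\|,\|Z_2\|\le4^{-p}\eta\theta$. For large $C_3$, Markov's inequality gives
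$$\Pr[\mathcal E\text{ fails}]\le Ck2^{-p}/(\eta\theta)\le\eta^2/32 .$$

Uniform signs satisfy the hypotheses of Lemma 7, by (2) with $\sigma\le3\theta$. Each $x'_e$ has mass at most 1. So by Lemma 4, $\Gamma_{t+1}(x')$ has mass at most $2+pm(K/\theta)^{2p}$. Bias changes its expectation by at most $\eta^2/32$.

Since $\Gamma_{t+1}(x')$ is nonnegative and has mean at most 1, conditioning on $\mathcal E$ raises its mean by at most $\eta^2/16$. Hence some seed in $\mathcal E$ satisfies the first inequality of (8).

**Step 3: the operator norm.** Let $P$ be the spectral projection of $X$ onto the eigenvalues of absolute value above $\Lambda/2$. Then $P=Q'Q$ for a symmetric $Q'$ with $\|Q'\|\le2^p$. On $\mathcal E$, therefore,
$$\|PYP\|\le\eta\theta,\qquad\|YP\|^2=\|PY^2P\|\le9\theta^2+\eta\theta\le10\theta^2 .$$
Write a unit vector as $z=z_1+z_2$ with $z_1=Pz$. Using $\|Y\|\le1$ and $\eta\le\theta$,
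$$\begin{aligned}|z^T(X+\eta Y)z|&\le(\lambda_t+\theta\eta^2)|z_1|^2+2\sqrt{10}\,\eta\theta|z_1||z_2|+321\theta|z_2|^2\\&\le(\lambda_t+2\theta\eta^2)|z_1|^2+331\theta|z_2|^2 .\end{aligned}$$
Since $\lambda_t\ge480\theta$, this proves the second inequality of (8).

**Step 4: space.** Enumerate the seeds. Use tests that accept whenever (8) holds, and accept only if (6) and (7) hold at time $t+1$. Take the first accepted seed.

The norm test needs relative accuracy $\eta^2/100$, hence $O(p)$ squarings. The loads and $\Gamma_{t+1}$ take $O(p)$ matrix products. They are $(m/\theta)^{O(p)}$-Lipschitz functions of $\Pi$, so the stated precision suffices. All numbers have $\mathrm{poly}(m)$ bits.

One step thus takes space $O(p^2\log m)$. There are at most $8/\eta^2=\theta^{-2}p^{O(1)}$ steps. The final $x$ is a $\theta$-colouring by (7). ∎

**Proof of Theorem 2.** If $\varepsilon\le n^{-1/2}$, output $G$. Otherwise apply Theorem 1 with error $\varepsilon/3$, and then the reduction of Section 5 using Proposition 8.

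Here $m_0=O(n\log n/\varepsilon^2)$, so $R=O(\log\log n)$. By (5), $1/\theta=O(R/\varepsilon)$ in every round, and so $p=O(\log(\varepsilon^{-1}\log n))$.

After clearing denominators, all weights have $O(\log N+R\log(\varepsilon^{-1}\log n))$ bits. Thus (F4) computes each new $\Pi$ within the claimed space. Composing the $R$ rounds proves the theorem. ∎

## 7. Proof of Theorem 3

In NC we can afford polylogarithmically many steps, so we may take $p=\lceil\log m\rceil$. However, each step can examine only polynomially many sign vectors. The next lemma supplies them, for arbitrary $\Pi$.

**Lemma 9.** Suppose $|v_e|\le\sigma$ for all $e\in A$, where $\sigma\ge m^{-1/2}$. One can construct in NC a list of $O(m)$ sign vectors whose uniform distribution is symmetric and pairwise uncorrelated, and whose members all satisfy
$$\|X(\xi_A)\|\le\sigma(\log m)^{O(1)}.$$

*Proof.* Put $l=\lceil\log m\rceil$ and $\beta=10l^2$. Let $\mathcal H$ list the rows of the Walsh–Hadamard matrix of order $2^l$, restricted to $m$ columns, together with their negatives. Its uniform distribution is symmetric and pairwise uncorrelated, and $|\mathcal H|\le4m$.

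**A splitting procedure.** Suppose at most $m$ vectors $c_e$, in dimension at most $m$, satisfy $\sum_ec_ec_e^T\preceq I$ and $|c_e|\le1/(2\beta)$. We find in NC signs $x_e$ with $\|\sum_ex_ec_ec_e^T\|\le1/l$.

Start at $x=0$. Let $U=\{e:|x_e|<1\}$, and take steps $x'=x+\xi_U/\beta$ with $\xi\in\mathcal H$. Define
$$F(x)=\operatorname{tr}\cosh\Big(\beta\sum_ex_ec_ec_e^T\Big),\qquad H(x)=\sum_e(1-x_e^2).$$
For uniform $\xi\in\mathcal H$, the matrix $Y=\sum_{e\in U}\xi_ec_ec_e^T$ satisfies $\|Y\|\le1$, $\mathbb EY=0$ and $\mathbb EY^2\preceq I/(4\beta^2)$.

The Golden–Thompson inequality $\operatorname{tr}e^{S+T}\le\operatorname{tr}(e^Se^T)$, together with $e^{\pm Y}\preceq I\pm Y+Y^2$, gives
$$\mathbb EF(x')\le\Big(1+\frac1{4\beta^2}\Big)F(x).$$
Also $\mathbb EH(x')=H(x)-|U|/\beta^2\le(1-\beta^{-2})H(x)$. So some $\xi$ has
$$\frac{F(x')}{F(x)}+\frac{H(x')}{H(x)}\le2-\frac3{4\beta^2}.$$
By the AM–GM inequality, this $\xi$ multiplies $FH$ by at most $1-1/(2\beta^2)$. Evaluating $F$ by its Taylor series for all $\xi$ in parallel, we find one that multiplies $FH$ by at most $1-1/(4\beta^2)$.

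Initially $FH\le m^2$. While $U$ is nonempty, $F\ge1$ and $H\ge1/\beta$. So the procedure ends after $O(\beta^2l)$ steps, and $F\le\beta m^2$ before the last step. The final norm is at most $(\ln(2\beta m^2)+1)/\beta\le1/l$.

**Partitioning $A$.** Split $A$ recursively, handling all parts at a given depth in parallel. We maintain that each part $S$ at depth $i$ satisfies
$$\sum_{e\in S}v_ev_e^T\preceq\kappa_iI,\qquad\kappa_i=\big((1+1/l)/2\big)^i .$$
If $2^i\sigma^2\le1/(4\beta^2)$, the procedure applies to $c_e=v_e/\sqrt{\kappa_i}$. The two sign classes then satisfy the bound at depth $i+1$.

Stop at the first depth where $s=2^i>1/(4\beta^2\sigma^2)$. Then $s\le m$, so $i\le l$ and $\kappa_i\le3/s$. Call the parts $A_1,\dots,A_s$.

**Signing the parts.** For $\omega=\pm1$, define the block-diagonal matrices
$$Z_j(\omega)=\omega\cdot\frac s3\bigoplus_{\chi\in\mathcal H}X(\chi_{A_j}).$$
They have norm at most 1 and dimension at most $4m^2$. By Lemma 5 with $\nu=4m^2$, we find in NC signs $\omega_j$ with
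$$\Big\|\sum_jZ_j(\omega_j)\Big\|\le\sqrt s\,(\log m)^{O(1)}.$$
If $s<(\log\nu)^{64}$, any signs satisfy this bound.

In every $\chi\in\mathcal H$, multiply the coordinates in $A_j$ by $\omega_j$. The list remains symmetric and pairwise uncorrelated. Each resulting vector $\xi$ satisfies
$$\|X(\xi_A)\|\le3s^{-1/2}(\log m)^{O(1)}\le\sigma(\log m)^{O(1)}.\qquad∎$$

**Proof of Theorem 3.** Run the walk of Section 5 with $p=\lceil\log m\rceil$. At each step use the list from Lemma 9 with $\sigma=3\theta$. It satisfies the hypotheses of Lemma 7 with $B=(\log m)^{O(1)}$. Take $\eta$ to be the largest power of two that is at most $(pB)^{-3}$.

Testing the list in parallel, we find a step that lowers $\Gamma$ by at least $\eta^2/8$. This maintains (6), so the walk ends after at most $8/\eta^2=(\log m)^{O(1)}$ steps.

At the end, $\Phi_t(x)\le2n$ gives
$$\|X(x)\|\le n^{1/(2p)}u_t\le160\theta .$$
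Thus $x$ is a $\theta$-colouring.

The reduction of Section 5 has logarithmically many rounds. In each round, $\Pi$ is computed in NC by (F4), and the weights grow by only polylogarithmically many bits. The whole algorithm is therefore in NC. ∎
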